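# A polynomial bound on Legendrian Reidemeister moves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a Legendrian link type $L$ in standard contact 3-space. We prove that the number of Legendrian Reidemeister moves needed to pass between two fronts of $L$ is bounded by a polynomial in their numbers of crossings and cusps. The degree depends only on the underlying smooth link. It follows that deciding whether a front represents $L$ is in NP.

## 1. Introduction

Świątkowski [19] showed that two fronts represent the same Legendrian link exactly when they are related by Legendrian Reidemeister moves, and Dynnikov and Prasolov [9] proved that this relation is decidable. Some computable function therefore bounds the number of moves, but their algorithm comes with no estimate for it.

Much more is known for smooth links. Hass and Lagarias [11] gave an exponential bound for the unknot, and Lackenby gave polynomial bounds, first for the unknot [14] and then for each link type [15]. These bounds do not carry over to fronts. A smooth isotopy can in general be made Legendrian only after the link is stabilised [10], and stabilisation can identify distinct Legendrian types. We know of no previous polynomial bound for any Legendrian type, even for the standard unknot, which has fronts that cannot be simplified monotonically [3]. Here we give such a bound for every type. The *complexity* of a front is its total number of crossings and cusps.

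**Theorem 1.1.** *For every Legendrian link type $L$ there is a polynomial $p_L$ such that any two fronts of $L$, with complexities $c_1$ and $c_2$, are related by at most $p_L(c_1)+p_L(c_2)$ Legendrian Reidemeister moves. Apart from its constant term, $p_L$ depends only on the smooth type of $L$.*

A short sequence of moves is a certificate, so the theorem has consequences for the problem of recognising $L$.

**Theorem 1.2.** *For every Legendrian link type $L$, deciding whether a given front represents $L$ is in NP.*

Searching through the possible certificates gives the following.

**Corollary 1.3.** *For every $L$, this problem can be solved deterministically in time $2^{\mathrm{poly}(c)}$, where $c$ is the complexity of the front.*

We deduce these results from a theorem about rectangular diagrams. The moves in it are defined in Section 2, and they are the ones that preserve the Legendrian type. We write $\tau(R)$ for the sum of the Thurston–Bennequin numbers of the components of $R$.

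**Theorem 1.4.** *For every smooth link type there are a polynomial $p$ and a constant $C$ with the following property. Any rectangular diagram $R$ of that type, with size $n$, can be converted to a diagram of size at most $C-\tau(R)$ by at most $p(n)$ exchange moves, type I stabilisations and type I destabilisations.*

The existence of such a sequence, with no bound on its length, is due to Dynnikov and Prasolov [6].

Two questions remain. We do not control how the constant term of $p_L$ grows as the Thurston–Bennequin number decreases, and we do not obtain an analogue for transverse links.

### 1.1. Outline of the proof

A rectangular diagram of a knot $K$ carries two Legendrian types, one for the standard contact structure and one for its mirror image. The size of the diagram is $-tb_+-tb_-$, where $tb_\pm$ are the two Thurston–Bennequin numbers. Our task is to raise $tb_-$ to a bounded value while keeping the first Legendrian type fixed.

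We begin by adding a parallel copy $K'$ of $K$ for which $tb_-$ is already bounded. We start with a distant copy and clasp it to $K$ finitely many times. A Legendrian finger can twist in only one direction, so we use a finger from each knot, one for each contact structure. LaFountain and Menasco [16] used stabilisations of opposite signs in this way for closed braids. To find short arcs for the fingers to follow, we use Lackenby's theorem on hierarchies [15, Theorem 15.1].

The knots now cobound an annulus, which may be exponentially complicated. We make it polynomially small by polynomially many exchange moves. The basic simplifications go back to Bennequin [1], Birman and Menasco [2], Cromwell [4] and Dynnikov [5]. The method of performing many of them in parallel, and of excluding large flat regions by finding a torus summand, is from [14, 15]. The versions there involve stabilisations of uncontrolled type, so we prove the statement that we need. We find the torus by a short pigeonhole argument.

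Finally we tile the annulus by rectangles, as in [7, 8]. If $tb_-(K)<tb_-(K')$, then a dividing arc cuts off a disc along $K$. We shrink this disc until it gives a destabilisation. This is a quantitative counterpart of the Key Lemma of [6].

### 1.2. Structure of the paper

Section 2 recalls rectangular diagrams. Section 3 gives a normal form for annuli, and Section 4 makes them small. Section 5 extracts a destabilisation from an annulus. These three sections are uniform in the link type. Sections 6 and 7 construct the parallel copy, and Section 8 completes the proofs.

### 1.3. Notation

We write $[x,y]$ for the interval of a circle that runs from $x$ to $y$ in the positive direction. Implied constants are absolute in Sections 2–5. After that, constants and polynomials may depend on the smooth link type and on choices made once for that type.

## 2. Rectangular diagrams

### 2.1. Definition

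Regard $S^3$ as the join of two circles with coordinates $\theta$ and $\varphi$. The first circle is the *binding*. The cone from the binding to the point $\varphi$ is a disc, the *page at time $\varphi$*. A point $(\theta,\varphi)$ of the torus $T^2$ determines a radius of this page. The vertical and horizontal circles of $T^2$ are *levels*.

A *diagram* is a finite set $G\subset T^2$ that meets each horizontal level in zero or two points. Its radii form a graph in $S^3$, also denoted $G$. This graph has *vertices* on the binding and *arcs*, each of which is a chord of its own page. The *size* $|G|$ is the number of arcs. If each vertical level also contains zero or two points, then $G$ is a *link diagram*.

The north-east and south-west corners of a rectangle in $T^2$ are *rising*. The other two corners are *falling*.

### 2.2. Moves

An *exchange move* interchanges two neighbouring parallel occupied levels whose points project into disjoint intervals of the other circle. It is realised by an isotopy. On a subdiagram it is an exchange move or has no effect. Cyclic permutations are not needed, since we work on the torus.

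Suppose that a rectangle meets a link diagram $R$ in exactly one corner, and that the two levels through the opposite corner miss $R$. Replacing the first corner by the other three is a *stabilisation*, and the inverse is a *destabilisation*. These have *type I* if the replaced corner is rising, and *type II* otherwise. Exchange moves and type I stabilisations and destabilisations are called *Legendrian moves*.

Suppose instead that a rectangle meets $R$ in exactly the two corners of one side, and that the level through the opposite side misses $R$. Replacing these corners by the other two is a *slide*. It is a composition of at most $|R|$ exchange moves.

We also use the generalised exchange move of [4, 5].

**Lemma 2.1.** *Let $X$ and $Y$ be adjacent intervals of the binding, and divide time into intervals $I_1$ and $I_2$. Suppose that no arc during $I_1$ has exactly one end in $X$, and no arc during $I_2$ has exactly one end in $Y$. Then $X$ and $Y$ can be interchanged by $O(|G|^2)$ exchange moves.*

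*Proof.* Move the arcs of $I_1$ with both ends in $X$ to the end of $I_1$. Move the arcs of $I_2$ with both ends in $Y$ to the end of $I_2$. The points over $X$ and those over $Y$ now project into disjoint intervals, so $X$ can be moved past $Y$ one level at a time. Finally, return the arcs to their original times. ∎

### 2.3. Thurston–Bennequin numbers

For a knot diagram $K$ and small $\varepsilon>0$, put
$$tb_+(K)=\mathrm{lk}(K,K+(\varepsilon,\varepsilon)),\qquad tb_-(K)=-\mathrm{lk}(K,K+(-\varepsilon,\varepsilon)).$$
We use the following standard facts [6, Section 2]. We have
$$|K|=-tb_+(K)-tb_-(K).$$
Exchange moves preserve both numbers. A type I stabilisation preserves $tb_+$ and lowers $tb_-$ by one, and a type II stabilisation does the reverse. By Bennequin's inequality [1], both numbers are bounded above in terms of the knot type.

### 2.4. Fronts

Given a link diagram, cut $T^2$ into a square and join the two points on each occupied level, with vertical segments passing over horizontal ones. Rotate anticlockwise through $45^\circ$, smooth the top and bottom corners, and turn the others into cusps. This is the *front* of the diagram. The Thurston–Bennequin number of each component is $tb_+$.

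**Lemma 2.2.**

1. *A front of complexity $c$ is isotopic through fronts to the front of a link diagram of size $O(c^2)$, which can be found in polynomial time.*
2. *On diagrams of size at most $n$, a Legendrian move or a change in where $T^2$ is cut alters the front by $O(n^3)$ Legendrian Reidemeister moves.*
3. *Two link diagrams have Legendrian isotopic fronts if and only if they are related by Legendrian moves.*

*Proof.* For (1), give the crossings and cusps distinct horizontal coordinates. Replace each of the at most $c$ strands between consecutive ones by boundedly many segments of slope $\pm1$, and rotate.

Part (3) is [18, Proposition 4.4], with reflected conventions. As in its proof, an exchange move within the square, or a type I stabilisation along a small rectangle, takes $O(n)$ Legendrian Reidemeister moves. The proof of [18, Lemma 4.3] expresses a cyclic permutation as $O(n)$ of these operations and their inverses. Each change in (2) is a composition of $O(n)$ operations of these three kinds. ∎

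## 3. Annuli in movie form

Throughout Sections 3 and 4, $G$ is a diagram of size $n$ that contains disjoint knots $K$ and $K'$ with odd linking number.

### 3.1. Standard collars

Orient $K$. A vertex of $K$ is *active* from the time of the arc entering it until the time of the arc leaving it. We assume that any other arc of $G$ at this vertex occurs while it is inactive.

For each arc of $K$, running from $x$ to $y$ say, choose one side of the arc in its page. Call the arc *falling* if this side contains the interval $(x,y)$ of the binding, and *rising* otherwise.

These choices define a thin annulus attached along $K$, which we call a *standard collar*. Near a vertex, it is swept out by short segments, one in each page for which the vertex is active. It meets the page of an arc in the arc itself and a short segment that leaves the midpoint on the chosen side. Along the first half of the arc it lies in earlier pages, and along the second half it lies in later pages.

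**Lemma 3.1.** *A standard collar with $a$ rising arcs has framing $tb_+(K)+a$.*

*Proof.* If every arc is falling, then the translates of $K$ by small positive multiples of $(1,1)$ can be drawn disjoint from the collar. So the framing is $tb_+(K)$. If every arc is rising, the same holds for $(-1,1)$, and the framing is $-tb_-(K)=tb_+(K)+|K|$. Changing one side changes the framing by $\pm1$. There are $|K|$ arcs, so each change from falling to rising adds $1$. ∎

Fix standard collars for $K$ and $K'$. A *standard annulus* is an embedded annulus with boundary $K\cup K'$ that agrees with these collars near its boundary, is otherwise disjoint from $G$, and is transverse to the binding. Its *weight* $w(S)$ is the number of points where its interior meets the binding.

Since the linking number is odd, neither knot bounds a disc or Möbius band that misses the other. In particular, a standard annulus is incompressible in the complement of $G$.

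### 3.2. Movies

A *movie* consists of a finite set of *interior vertices* on the binding, disjoint from $G$, and a system of disjoint chords in each page. The chords pair off the interior vertices and the active vertices of $K\cup K'$, and they cross no arc of $G$. The system changes only at finitely many *events*, of two kinds.

- At a *saddle*, two chords $ab$ and $cd$ that border a common region are replaced by $bc$ and $da$. Here $a,b,c,d$ are in cyclic order.
- A *shift* occurs at each arc of $K\cup K'$. If the arc runs from $x$ to $y$, then a chord $xz$ is replaced by $zy$, where $z$ lies on the chosen side.

A movie sweeps out an embedded surface with the given collars. The same definition without shifts or active vertices gives closed surfaces.

Apart from spheres swept out by a single chord, the surface has a cell structure with a quadrilateral for each saddle and a triangle for each shift. Its interior edges correspond to the lifetimes of the chords. Counting cells gives
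$$\chi=w-\#\{\text{saddles}\},\tag{1}$$
which also holds for those spheres.

### 3.3. Normal form

The vertices of $G$ divide the binding into open intervals, called *gaps*. A *site* is a gap or a vertex of $G$. The *type* of a chord is the pair of sites containing its ends. The type of a saddle is given by the types of its old and new chords.

A movie is *normal* if the ends of each chord, and the four vertices of each saddle, lie in distinct sites. A *schedule* divides time into *periods*. Each period contains either one arc of $G$ and no saddles, or no arcs and saddles of only one type.

**Lemma 3.2.** *If a standard annulus exists, then one of least weight is given by a normal movie with a schedule of $O(n^3)$ periods.*

*Proof.* Take a standard annulus of least weight, in general position. Choose pages just before and just after each arc of $G$. Between such a pair the annulus is a product, apart from a possible shift. The rest of $S^3$ is divided into $n$ balls.

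Compress along innermost closed curves in the chosen pages, and then as far as possible inside the balls, discarding closed components. By incompressibility, the result is a standard annulus of no greater weight. It meets the chosen pages in chords and each ball in discs.

No disc meets a gap twice. Otherwise, take two closest points of a gap that lie on a common disc. Every other boundary curve in that ball crosses the segment between them an even number of times, and hence not at all. The segment can then be pushed through the disc, which lowers the weight by two.

Thus each disc has $O(n)$ vertices. The discs in a ball fall into $O(n)$ parallel families, because their boundaries are disjoint curves on a sphere with $O(n)$ marked points. Keep one disc from each family. Their boundaries give an initial and a final system of $O(n^2)$ chords.

Choose a final chord $uu'$ that joins consecutive vertices of this system. If it is not yet present, create it by a saddle between the chords at $u$ and $u'$. Then ignore $u$ and $u'$, and repeat. Each saddle splits a boundary curve in two. Hence these saddles sweep out discs with the given boundaries, and each involves the vertices of a single disc. Now restore the parallel copies. Each saddle becomes a period of parallel saddles. ∎

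### 3.4. Summands

Take $S$ as in Lemma 3.2. During each period it falls into discs, called *pieces*. There is one for each event and one for each chord that does not change. Two pieces have the same *type* if they lie in the same period and their chords have the same types. Disjoint chords have $O(n)$ types, so there are at most $e$ types of piece, where $e=O(n^4)$.

Identifying pieces of the same type gives a branched surface $B$. A vector of multiplicities satisfies the *matching equations* if, between any two consecutive periods, it gives the same number of chords of each type on both sides. Such a vector determines a movie, because the chords can be drawn disjointly in only one way and each saddle must use the innermost available chords.

The types that involve a vertex of $G$ have multiplicity one in $S$. A solution in which they all have multiplicity one gives a surface with the same collars as $S$. A solution in which they all vanish gives a closed surface. We write $[F]$ for the vector of such a surface $F$. By (1), both $w$ and $\chi$ are linear in $[F]$.

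Among the standard annuli of least weight carried by $B$, choose $S$ to have the fewest pieces. We call such an annulus *efficient*.

**Lemma 3.3.** *Let $Y$ be an annulus, disjoint from $G$ and the binding, that is properly embedded in $S^3$ cut open along $S$. If one boundary curve of $Y$ bounds a disc $D$ in $S$, then the other bounds a disc $D'$ in $S$, and $w(D)=w(D')$.*

*Proof.* The disc $D'$ exists by incompressibility. Suppose that $w(D)<w(D')$. Then $D'$ is not contained in $D$. Replacing $D'$ by the union of $Y$ and a push-off of $D$ gives a lighter standard annulus, which is impossible. The other inequality is symmetric. ∎

The next proof adapts the argument on disc patches of Jaco and Oertel [13].

**Lemma 3.4.** *If $S$ is efficient, then no non-empty closed surface $T$ carried by $B$ satisfies $[T]\le[S]$ and $\chi(T)\ge0$.*

*Proof.* First suppose that $[S]=[F]+[\Sigma]$ for a sphere $\Sigma$. Place $F$ and $\Sigma$ transverse to each other and to the fibres of a neighbourhood of $B$. Among all such decompositions and positions, minimise the number of intersection curves. This number is positive, since $S$ is connected.

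We recover $S$ by regular exchange along these curves. The curves cut $F$ and $\Sigma$ into *patches*, which we regard as subsurfaces of $S$. Each curve leaves an annulus of fibre segments joining two adjacent sheets of $S$. Give each sector of $B$ unit area.

Since $\Sigma$ is a sphere, some patch is a disc. Let $D$ be one of least area, let $Y$ be the annulus at its boundary, and let $D'$ be given by Lemma 3.3.

Suppose that $D$ and $D'$ leave $Y$ on opposite sides. Adjacent sheets over a piece, chord or vertex of $B$ remain adjacent as far as an interior vertex. We may therefore push a finger of $Y$ through the product region between them and across a segment of the binding. One of the two discs gains a vertex and the other loses one. This contradicts Lemma 3.3.

So the discs leave $Y$ on the same side. Replacing $D'$ by a parallel copy of $D$ then gives a standard annulus of the same weight carried by $B$. By efficiency, the area of $D'$ is at most that of $D$. But $D'$ contains a disc patch, so it is itself a patch. One of $D,D'$ lies in $F$ and the other in $\Sigma$. Swapping them removes an intersection curve, a contradiction.

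Hence no sphere $\Sigma$ satisfies $[\Sigma]\le[S]$. If $T$ is as in the statement, it follows that $\chi(T)=0$. The surface with vector $[S]-[T]$ has Euler characteristic zero and has no sphere or disc components. So each of its components has Euler characteristic zero. The component containing $K$ is not a Möbius band, and it is therefore a standard annulus lighter than $S$. This is a contradiction. ∎

**Corollary 3.5.** *An efficient annulus satisfies $\log w(S)=O(e\log e)$.*

*Proof.* Consider the matching equations, the equation $\chi=0$, and the equations stating that all types involving a vertex of $G$ have equal multiplicity. This is a homogeneous system in at most $e$ variables with bounded coefficients. By Lemma 3.4, $[S]$ is not a sum of two non-zero non-negative integral solutions. So it is either primitive on an extreme ray, or a combination of at most $e$ primitive extreme vectors with coefficients in $[0,1)$. Cramer's rule gives the bound, as in [12, Lemma 6.1]. ∎

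## 4. Making an annulus polynomially small

Let $S$ be an efficient annulus.

### 4.1. Runs

The *valence* of a vertex is the number of events in which it takes part. An interior vertex has valence at least two, because its partner changes at each event.

A *run* is a maximal set of consecutive interior vertices in a gap that lie in pieces of the same type during every period. The pieces of one type meet a gap in consecutive vertices, so there are $O(e)$ runs. The edges at a run that are created in a given period are parallel, and so their other ends are also consecutive.

An interior vertex is *flat* if it has valence four and all its events are saddles. A *frame* at a flat vertex identifies its four edges with the compass directions, respecting their cyclic order up to reversal. The *colour* of a frame records the run of the vertex, and the period in which the edge in each direction is created. There are $O(e)$ colours.

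A frame can be transported along an edge to a neighbouring flat vertex, using the two adjacent quadrilaterals. A *chart* on a connected set $Q\subset\mathbb Z^2$ assigns frames to the points of $Q$, compatibly with transport. Its *pattern* is the resulting colouring of $Q$.

**Lemma 4.1.** *There is an integer $E=O(e)$ such that charts on any finite connected set $Q$ have at most $E|Q|$ patterns.*

*Proof.* Add the points of $Q$ one at a time, each adjacent to an earlier one. A chart is determined by its frame at the first point. These frames fall into $O(e)$ intervals of constant colour.

Inductively, the initial frames that extend to the points added so far are divided into intervals. On each interval the pattern is constant, and the frames at any one point lie at consecutive vertices. The vertices at the next point are then consecutive too. Subdivide the interval wherever they pass from one run to another, and discard the parts where they are not flat. The new colour is constant on each remaining part.

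A frame at the new point determines the initial frame, and only $O(e)$ frames lie at the ends of runs. So the number of intervals grows by $O(e)$. ∎

### 4.2. Flat regions

Put
$$V=25E^2,\qquad H=5EV,\qquad \Lambda=4EV^2,\qquad \rho=2H.$$
A vertex is *good* if it is flat and every piece containing it has a type of multiplicity at least $\Lambda$ in $S$. All other vertices, including those on $\partial S$, are *bad*.

**Lemma 4.2.** *No chart on $[-\rho,\rho]^2$ has only good vertices.*

*Proof.* Suppose that there is one, with pattern $c$. Consider the cross whose four arms have length $H$. By Lemma 4.1 it has at most $5EH=V^2$ patterns. So two of its translates, with centres $(i,j)$ and $(i',j')$ in $[0,V]^2$, have the same pattern. After exchanging the axes if necessary, we may assume that $i<i'$. Put $d=j'-j$. Then
$$c(i',y)=c(i,y-d)\qquad\text{for } |y-j'|\le H.\tag{2}$$

Now let $Q$ be the union of the segment from $(0,0)$ to $(i'-i,0)$ and the segment from $(0,-V)$ to $(0,V)$. It has at most $4EV$ patterns. So its translates by $(i,y_1)$ and $(i,y_2)$ have the same pattern, for some $j\le y_1<y_2\le j+4EV$. Put $k=y_2-y_1$. Rows $y_1$ and $y_2$ agree between columns $i$ and $i'$. Also, column $i$ has period $k$ on $[y_1-V,y_2+V]$.

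Form a finite 4-regular graph on the lattice points with $i\le x<i'$ and $y_1\le y<y_2$. Close up each column cyclically, and join $(i'-1,y)$ to $(i,y-d)$, with the second coordinate taken modulo $k$. By (2) and the two properties just noted, every pair of colours that is adjacent in this graph is adjacent in the chart, in the same direction.

Each vertex of the graph specifies a type of piece in every period. The two ends of each edge agree on the type and lifetime of its chord. So, for each type of piece, equally many graph vertices occupy each of its sites. These numbers satisfy the matching equations, and they define a non-empty closed surface $T$.

Each vertex lies in four saddles and each saddle has four vertices, so $\chi(T)=0$ by (1). The graph has at most $\Lambda$ vertices, all with good colours, so $[T]\le[S]$. This contradicts Lemma 3.4. ∎

**Proposition 4.3.** *There is an absolute constant $C$ such that, if $w(S)\ge Ce^{12}$, then some run consists of at least $\max\{2,\,w(S)/(Ce^7)\}$ vertices of valence two or three.*

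*Proof.* Let $v$ be the number of interior vertices of valence two or three, and let $k=|K|+|K'|$. By (1) there are $w(S)$ saddles, and there are $k$ shifts. Counting the corners of the faces gives
$$\sum_{\text{interior }x}(\operatorname{val}x-4)+\sum_{x\in\partial S}\operatorname{val}x=3k .$$
At most $4e\Lambda$ vertices lie in pieces whose type has multiplicity less than $\Lambda$. Hence the total number $b$ of edge ends at bad vertices is $O(v+e\Lambda)$.

Starting from a good vertex, grow a square chart. It can be enlarged as long as all its vertices are good. By Lemma 4.2, a bad vertex is reached within radius $\rho$. So the good vertex is joined to a bad one by a path that passes through good vertices, turns at most once, and has straight parts of length at most $\rho$. Read backwards, such a path is determined by its first edge, two lengths and a direction of turning. Therefore
$$w(S)=O(\rho^2b)=O(e^6v+e^{12}).$$
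Since there are $O(e)$ runs, the proposition follows. ∎

### 4.3. Removing a run

**Lemma 4.4.** *Let $U$ be a run of $m\ge2$ vertices of valence two or three. After $O(n^2)$ exchange moves on $G$, there is a standard annulus of weight $w(S)-2m$. Each arc of $K\cup K'$ remains rising or falling as before.*

*Proof.* The pieces at $U$ have multiplicity at least two, so they contain only interior vertices. The events at $U$ form two or three groups of $m$ consecutive parallel saddles. We treat each group as one saddle, each block of $m$ consecutive vertices as one vertex, and each family of $m$ parallel chords as one chord.

*Valence two.* Say that $U$ is joined to $U_1$ during $I_1$ and to $U_2$ during $I_2$. Write the binding in cyclic order as
$$U_1,\ X,\ U,\ Y,\ U_2,\ Z .$$
During $I_1$, no chord or arc has exactly one end in $X$. The same holds for $Y$ during $I_2$. Rearrange the binding as
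$$Y,\ U^*,\ X,\ Z,$$
where the new block $U^*$ takes the place of $U_2$ during $I_1$ and of $U_1$ during $I_2$. Delete the chords and the two saddles at $U$.

Chords remain disjoint, and every other event keeps the cyclic order of its vertices. At a deleted saddle, the chord from $U_2$ before it and the chord from $U_1$ after it, or vice versa, end at the same block of $Z$. So the two halves fit together into a movie. By Lemma 2.1, $G$ has changed by $O(n^2)$ exchange moves.

The new surface is connected, and it has $2m$ fewer interior vertices and $2m$ fewer saddles. By (1) it is an annulus.

*Valence three.* Let the partners of $U$ be $U_1,U_2,U_3$, where $U,U_1,U_2,U_3$ are in cyclic order. After reversing time if necessary, they occur in this order. While the chord $UU_2$ is present, it separates the page into a side containing $U_1$ and a side containing $U_3$. The saddle that creates this chord takes place on the first side, and the saddle that destroys it takes place on the second.

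Move all intervening events and arcs on the second side to just before the first saddle. Move those on the first side to just after the second saddle. This takes $O(n^2)$ exchange moves, and the two saddles become consecutive. Together they replace
$$UU_1,\ U'U_2,\ U''U_3\qquad\text{by}\qquad U_1U',\ U_2U'',\ U_3U,$$
where $U,U_1,U',U_2,U'',U_3$ are in cyclic order.

We can achieve the same change by a saddle between $U'U_2$ and $U''U_3$, followed by a saddle between $UU_1$ and $U'U_3$. Both sequences sweep out discs with the same boundary. Now $U$ has valence two, and the first case applies. ∎

### 4.4. The resulting bound

**Theorem 4.5.** *Suppose that a standard annulus exists. After polynomially many exchange moves on $G$, there is a standard annulus, given by a movie, with weight $O(n^{48})$. The polynomial is absolute, and each arc of $K\cup K'$ remains rising or falling as before.*

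*Proof.* Choose an efficient annulus. If its weight is at least $Ce^{12}$, apply Proposition 4.3 and Lemma 4.4, and start again with the new diagram. Each round multiplies the least weight by at most $1-1/(Ce^7)$. By Corollary 3.5, there are $O(e^8\log e)$ rounds. ∎

## 5. From an annulus to a destabilisation

The aim of this section is the following result.

**Proposition 5.1.** *Let $R$ be a link diagram with components $K$ and $K'$ that cobound an annulus missing the other components. Suppose that its framing $f$ is odd, that $tb_+(K)\le f$ and $tb_+(K')\le f$, and that*
$$tb_-(K)<tb_-(K')<-f.$$
*Then, after a number of exchange moves bounded by an absolute polynomial in $|R|$, the component $K$ admits a type I destabilisation in $R$.*

### 5.1. Strips

Consider rectangles $r_1,\dots,r_\ell$ in $T^2$. Suppose that the corners of $r_i$ are $p_{i-1},q_i,p_i,o_i$ in cyclic order, where $p_{i-1}$ and $p_i$ are falling. Suppose also that $q_i$ and $q_{i+1}$ lie on the same level through $p_i$. The levels through the points $q_i$ are *inner*. The other level through $p_i$ is *outer*, and we denote it by $u_i$.

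Call the corners and the points of $R$ *marked*. The rectangles form a *strip* for $R$ if the following conditions hold.

- **(S1)** No rectangle contains a marked point other than its own corners. Two rectangles with a common corner lie in opposite quadrants there.
- **(S2)** The corners in $R$ are $p_0$, $p_\ell$ and some of the $q_i$. The remaining $q_i$ coincide in pairs. If $q_i=q_j$, then the indices between $i$ and $j$ are paired among themselves. No other corners coincide.
- **(S3)** The outer levels are distinct from each other and from the inner levels. Only $u_0$ and $u_\ell$ meet $R$.

A *closed strip* is defined in the same way, with $R$ empty and indices taken modulo $\ell$. The operation in the next proof is a form of the wrinkle reduction of [8].

**Lemma 5.2.** *If $R$ has a strip of length $\ell$, then after $O(\ell|R|^2)$ exchange moves the component containing $p_0$ admits a type I destabilisation. There are no closed strips.*

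*Proof.* Suppose that $q_1\in R$. If $\ell=1$, then $r_1$ gives a type I destabilisation. Otherwise, slide $p_0$ and $q_1$ across $r_1$. The rectangles $r_2,\dots,r_\ell$ form a strip for the new diagram.

If $q_1\notin R$, then $q_i=q_{i+1}$ for some $i$, by (S2). After reflecting in the diagonal if necessary, the two rectangles at this corner are
$$r=[\theta_1,\theta_2]\times[\varphi_1,\varphi_2],\qquad r'=[\theta_2,\theta_3]\times[\varphi_2,\varphi_1],$$
where $\theta_1$ and $\theta_3$ give the levels $u_{i\pm1}$. By (S1) and (S3), $\theta_1,\theta_2,\theta_3$ are distinct and in cyclic order. Put $X=(\theta_1,\theta_2)$ and $Y=(\theta_2,\theta_3)$.

Apart from the corners of $r$ and $r'$, the marked points over $X\cup\{\theta_1\}$ have heights in $(\varphi_2,\varphi_1)$, and those over $Y\cup\{\theta_3\}$ have heights in $(\varphi_1,\varphi_2)$. Delete $r$ and $r'$, and change the order of the vertical levels from
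$$\theta_1,\ X,\ \theta_2,\ Y,\ \theta_3\qquad\text{to}\qquad Y,\ \theta_1,\ \theta_3,\ X.$$
On $R$, this takes $O(|R|^2)$ exchange moves.

Suppose that $R$ meets both $\theta_1$ and $\theta_3$. Then $\ell=2$, and $R$ contains $(\theta_1,\varphi_2)$ and $(\theta_3,\varphi_2)$. Its other point on $\theta_1$ has a height $\varphi^*\in(\varphi_2,\varphi_1)$, and its other point on $\theta_3$ has height in $(\varphi_1,\varphi_2)$. So the thin rectangle $[\theta_1,\theta_3]\times[\varphi_2,\varphi^*]$ meets $R$ in exactly three corners, omitting the north-east one. It gives a type I destabilisation.

Otherwise, merge the levels $\theta_1$ and $\theta_3$. This identifies $p_{i-1}$ with $p_{i+1}$. We claim that the remaining rectangles form a strip of length $\ell-2$. Conditions (S2) and (S3) are immediate. To check (S1), let $s$ be a remaining rectangle.

If $\varphi_1$ or $\varphi_2$ is interior to its vertical range, then its horizontal range avoids $\theta_1,\theta_2,\theta_3$. So $s$ moves rigidly with all the marked points over that range.

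If not, then $s$ lies in one of the two bands bounded by $\varphi_1$ and $\varphi_2$, say the one containing $r$. It has no corner in common with $r$, since it would have to lie in the opposite quadrant. The rearrangement preserves the cyclic order of all marked points of this band other than the corners of $r$. Any corner of $r$ that survives is merged with a corner of $r'$. So $s$ acquires no new marked point. This proves the claim, and the first statement follows by induction.

The same operation shortens a closed strip until $\ell=2$. Its two rectangles then share three corners, and hence all four. This contradicts (S2). ∎

### 5.2. Tiling the annulus by rectangles

Let $S$ be a standard annulus for two components of $R$, given by a movie. We choose a moving point of the page, called the *centre*. At a saddle it is the saddle point, and at the time of an arc of $R$ it is the midpoint of that arc. Just before and after an event, it lies in the region through which the event takes place. Between consecutive such times it crosses each chord at most once.

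At each event and each crossing, add the centre as a vertex of $S$, and join it within the page to the vertices involved. This divides $S$ into $O((w(S)+|R|)^2)$ quadrilaterals. Each vertex of this subdivision determines a level, and each edge determines a point of $T^2$. The boundary edges are the points of $K\cup K'$.

A quadrilateral is swept out by a chord during a time interval $[\varphi_1,\varphi_2]$ in which the centre stays on one side of it. Let $[\theta_1,\theta_2]$ be the interval of the binding on the other side. We identify the quadrilateral with the rectangle $[\theta_1,\theta_2]\times[\varphi_1,\varphi_2]$, whose corners are its four edges.

The centre is only ever joined to the binding within its own region. So these rectangles satisfy (S1). Inspection of a shift shows that the two points of a falling arc are falling corners, and those of a rising arc are rising corners.

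### 5.3. Finding a strip

*Proof of Proposition 5.1.* By Lemma 3.1, we can choose standard collars with framing $f$. The numbers of falling arcs are $-tb_-(K)-f$ on $K$ and $-tb_-(K')-f$ on $K'$. Thus $K$ has at least two, and it has more than $K'$. Choose the rising arcs of $K$ to be consecutive.

The given annulus can be isotoped to be standard. Apply Theorem 4.5, and tile the resulting annulus $S$ by polynomially many rectangles.

In each quadrilateral, join the midpoints of the two falling edges. These segments form a properly embedded 1-manifold $\delta$. It has more endpoints on $K$ than on $K'$, so some arc of $\delta$ has both ends on $K$. Take an outermost one, cutting off a disc $\Delta$.

Let $r_1,\dots,r_\ell$ be the rectangles along this arc, labelled so that the edges $q_i$ lie in $\Delta$. Assume for now that $\Delta$ contains no closed curve of $\delta$. Then each $q_i$ lies on $K$ or is shared with another $r_j$. The shared edges are paired as in (S2), because $\Delta$ is a disc. However, outer levels may coincide, and the corners $o_i$ may coincide or lie in $R$. We remove these coincidences by a perturbation.

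Let $p_0^*$ and $p_\ell^*$ be the other points of $K$ on $u_0$ and $u_\ell$. The rising points of $K$ are consecutive, and $K$ has at least four falling points. So $u_0\ne u_\ell$, and at least one of $p_0^*,p_\ell^*$ is falling. After reversing the numbering if necessary, $p_\ell^*$ is falling. It is then not a corner of any $r_i$.

Choose small generic numbers $0<\varepsilon_1<\dots<\varepsilon_\ell$. For each $i\geq 1$, move the sides of $r_i$ and $r_{i+1}$ that lie on $u_i$ through distance $\varepsilon_i$, in the direction that shrinks $r_i$. When $i=\ell$, move $p_\ell$ and $p_\ell^*$ with the side of $r_\ell$. This does not change the combinatorics of $R$.

If $o_j$ was a point of $R$, then that point now lies outside $r_j$. If $o_i=o_j$ with $i<j$, then the side of $r_j$ on $u_j$ has retreated by $\varepsilon_j$, while the side of $r_i$ on the same level has advanced by less. So these corners separate. No new incidences are created, since the perturbation is small. We now have a strip, and Lemma 5.2 gives the destabilisation.

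It remains to exclude closed curves of $\delta$ in $\Delta$. Take an innermost one, and label the rectangles along it cyclically, with the $q_i$ inside. Some $o_i$ is not shared with another of these rectangles, as otherwise they would form a closed surface. Number them so that this is $o_1$. The same perturbation, with $R$ ignored, produces a closed strip. This contradicts Lemma 5.2. ∎

## 6. Extending a diagram to a graph

### 6.1. Ribbons

Let $\Gamma$ be a fixed 3-connected trivalent graph in $S^3$. We call its trivalent points *nodes*. A *ribbon* is a compact surface that has $\Gamma$ as a spine. Any two ribbons differ, up to isotopy, by half twists along the edges. Fix a ribbon $F$.

**Lemma 6.1.** *A ribbon that can be drawn with $N$ crossings differs from $F$ by $O(N+1)$ half twists along each edge.*

*Proof.* By 3-connectedness, a given edge is the intersection of two cycles. Consider the linking number of one cycle with the two-sided push-off of the other from the ribbon. A half twist along the given edge changes it by $\pm1$, according to the sense of the twist. Twists along other edges do not change it. It is constant for $F$, and it is $O(N+1)$ for the other ribbon. ∎

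### 6.2. A small spine for the exterior

We use the following case of Lackenby's theorem [15, Theorem 15.1]. The hierarchy is supplied by Theorem 3.6 and Remark 3.7 of [15], and the associated cell structure is described in Section 17 there.

**Theorem 6.2 (Lackenby).** *Let $J$ be a non-split link, other than the unknot, such that every JSJ piece meeting the boundary of its exterior is hyperbolic. There are a cell structure on the exterior and a polynomial $q$ with the following property. Any diagram of $J$ of size $n$ can be changed by at most $n^2q(n)$ exchange moves so that a copy of the 2-skeleton is an admissible hierarchy of binding weight at most $q(n)$.*

The hypothesis on JSJ pieces makes the initial boundary pattern empty. So the preliminary stabilisations in the proof of that theorem do not arise.

We need only the following features of admissibility. The 0-cells lie on the binding, and the 1-skeleton consists of $O(q(n))$ chords of pages. At each vertex, the 2-cells are radially foliated by the pages and turn through an angle of at most $2\pi$. Along each chord, each 2-cell has at most one tangency with a page.

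### 6.3. Graphs containing the link

**Proposition 6.3.** *Let $\Gamma$ be a 3-connected trivalent graph that contains disjoint links $K$ and $K^\circ$ as unions of cycles. Suppose that $K$ is non-split and is not the unknot, and that $K^\circ$ lies in a ball missing $K$. Any diagram $R$ of $K$ of size $n$ can be changed, by polynomially many Legendrian moves, into the subdiagram representing $K$ in a diagram of $\Gamma$ of polynomial size. The subdiagram representing $K^\circ$ has bounded size.*

*Proof.* For each component $K_i$, choose an odd integer $f_i$ that is at least its maximal Thurston–Bennequin number. Let $K^*$ be a nearby push-off of $K$ with these framings, along annuli $A_i$ that meet $\Gamma$ only in $K$. We first regard $R$ as a diagram of $K^*$.

*Step 1. Drawing $\Gamma$ in the complement of $R$.*

Choose a knot in $T^2\times I$ with hyperbolic complement [17]. Place a copy in a thin collar around each component of $K^*$, using the zero framing. The union $J$ of these knots and $K^*$ satisfies the hypotheses of Theorem 6.2, and $\Gamma$ lies in its exterior.

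Isotope $\Gamma$, once and for all, into a regular neighbourhood of the 1-skeleton. It then consists of parallel strands along the 1-cells and tangles near the 0-cells. We can arrange that $K^\circ$ lies near a single 0-cell.

The diagram $R$ extends to a diagram of $J$ of size $O(n^2)$. Apply Theorem 6.2. Replace each chord of the 1-skeleton by parallel arcs in nearby pages, replace each vertex by a cluster of vertices, and insert the tangles. By the conditions on the 2-cells, the strands twist boundedly often along each chord, and only finitely many local pictures occur at the 0-cells.

After deleting the added knots, we have a diagram $G$ of $\Gamma\cup K^*$ of polynomial size. In it, $K^\circ$ has bounded size, and $K^*$ is represented by a diagram obtained from $R$ by exchange moves.

We now perform Steps 2 and 3 for each $i$ in turn.

*Step 2. Making $A_i$ standard.*

After boundedly many type I stabilisations, $tb_-(K_i^*)\le-f_i$, and $K_i^*$ has at least as many vertices as $K_i$ has nodes. By Lemma 3.1, $K_i^*$ has a standard collar with framing $f_i$.

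Orient $K_i$. By adding a vertex and an arc to the third edge at each node of $K_i$, we can arrange that this edge arrives while the node is inactive. Along each edge of $\Gamma$ in $K_i$, the annulus $A_i$ twists relative to a standard collar. By Lemma 6.1, it does so only polynomially many times.

As in Lemma 3.1, the standard collars along this edge realise every twisting between those given by the translations $(\varepsilon,\varepsilon)$ and $(-\varepsilon,\varepsilon)$. A type II stabilisation of the edge extends this range by one downwards, and a type I stabilisation extends it by one upwards. So, after polynomially many stabilisations of $K_i$, the annulus $A_i$ can be isotoped to be standard.

*Step 3. Transferring the nodes to $K_i^*$.*

Apply Theorem 4.5 to $K_i$ and $K_i^*$. We obtain a standard annulus $S$ given by a movie of polynomial weight. It does not matter whether $S$ is isotopic to $A_i$.

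Choose disjoint arcs in $S$ from the nodes of $K_i$ to distinct vertices of $K_i^*$. They can run beside $K_i$, then beside one simple edge path across $S$, and then beside $K_i^*$. Pushing them across the shift triangles, we may assume that they follow interior edges, using each boundedly often.

Realise each passage along an edge by a chord in its own page. Realise each passage near a vertex by a new vertex close to it. The passages near one vertex are disjoint arcs in a disc transverse to the binding, so this changes the arcs only by an isotopy.

Add these paths to $G$ and delete the arcs of $K_i$. The size remains polynomial. Sliding $K_i^*$ across $S$ shows that the new graph is isotopic to the old graph with $K_i^*$ removed. Thus $K_i^*$ now plays the role of $K_i$ in $\Gamma$, and the remaining annuli still exist.

After the last component we have the required diagram. The subdiagram $R$ has undergone only Legendrian moves, and the subdiagram for $K^\circ$ only exchange moves. ∎

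## 7. Constructing the parallel copy

**Proposition 7.1.** *For every non-split link type there are a polynomial $p$ and a constant $C$ with the following property. Any diagram $R$ of that type, with size $n$, can be changed by at most $p(n)$ Legendrian moves so that it lies in a link diagram $R\cup R'$ of size at most $p(n)$. Each component $K_i$ of $R$ cobounds an annulus with a component $K_i'$ of $R'$, missing the other components. Its framing $f_i$ is odd, and*
$$tb_+(K_i)\le f_i,\qquad tb_+(K_i')\le f_i,\qquad -C\le tb_-(K_i')<-f_i .$$

*Proof.* Fix odd integers $f_i$ that are at least the maximal Thurston–Bennequin numbers of the components. The upper bound on $tb_-(K_i')$ can be arranged at the end by boundedly many type I stabilisations of $R'$, so we ignore it.

For the unknot, take $f_1=1$ and let $R'$ be a meridian of size two. The resulting Hopf link bounds an annulus with framing $1$.

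Otherwise, let $K$ be a fixed link of the given type, and let $K'$ be its push-off with framings $f_i$. In a planar projection, changing some crossings between $K$ and $K'$ makes $K'$ lie above $K$. So $K\cup K'$ is obtained from the distant union of $K$ and a copy $K^\circ$ by forming clasps along disjoint arcs $a_1,\dots,a_M$.

Here a *clasp* is formed by pushing a finger of one strand along a band with core $a_j$ and through the other strand. Along a given arc, the clasps that change the linking number by a given sign differ by full twists of the band.

Add further edges, joining points of $K\cup K^\circ$, to obtain a 3-connected trivalent graph $\Gamma$. Fix a ribbon containing the required bands. Apply Proposition 6.3, and let $R^\circ$ be the subdiagram for $K^\circ$. It has bounded size, so $tb_-$ is bounded on its components. The added edges serve only in Lemma 6.1, and we now erase them.

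Consider one path $a_j$. After stabilising it a few times, choose an arc in its middle. Say that this arc occurs at time $\varphi$ and runs from $\theta_1$ to $\theta_2$, where $\theta_1$ is the end towards $K$. Choose a generic $\theta\in(\theta_1,\theta_2)$, and cut the path there. The first half now ends at $(\theta-\eta,\varphi)$. Perturb the second half to end at $(\theta+\eta,\varphi')$, where $\varphi'=\varphi\pm\varepsilon/2$ and $\varepsilon,\eta$ are small.

The first half is a sequence of points $v_1,v_2,\dots$ in which consecutive points share a level and $v_1$ lies on a level of $R$. Let $p$ be the point of $R$ that precedes $v_1$ on that level. Stabilise $R$ along a rectangle of thickness $\varepsilon$ that has south-west corner $p$ and a side running from $p$ to $v_1$. This stabilisation has type I. It makes $v_1$ a point of $R$, so $v_2$ now lies on a level of $R$. Repeating this pushes a finger of $R$ along the band between the first half and its translate by $(\varepsilon,\varepsilon)$.

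Apply the reflection of this procedure in $\theta$ to the second half. It pushes a finger of $R^\circ$, by type II stabilisations, along the band between that half and its translate by $(-\varepsilon,\varepsilon)$. This preserves $tb_-$ on $R^\circ$.

The fingers end on the neighbouring vertical levels $\theta\mp\eta$, at the interleaved pairs of heights $\{\varphi,\varphi+\varepsilon\}$ and $\{\varphi',\varphi'+\varepsilon\}$. Interchanging these two levels passes one finger through the other. It forms a clasp along $a_j$, and it changes neither $R$ nor $R^\circ$ combinatorially. The two choices of $\varphi'$ give clasps of opposite signs, and we take the required sign.

By Lemma 6.1, this clasp differs from the required one by polynomially many full twists. We correct it by stabilising the path before pushing the fingers. By Section 2.3, a type II stabilisation of the first half lowers the framing of its band by one. A type I stabilisation of the second half raises the framing of its band by one. So polynomially many such changes produce the required clasp.

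Doing this for every $j$ gives a diagram $R\cup R'$ of $K\cup K'$, in which $R'$ has the same values of $tb_-$ as $R^\circ$. ∎

## 8. From rectangular diagrams to Reidemeister moves

### 8.1. Non-split links

*Proof of Theorem 1.4 for non-split links.* Apply Proposition 7.1. As long as $tb_-(K_i)<tb_-(K_i')$ for some $i$, apply Proposition 5.1 to $R\cup R'$ and perform the destabilisation.

These moves preserve the link type of $R\cup R'$, and hence the existence of the annuli. They preserve $tb_+$ on every component and $tb_-$ on the components of $R'$. On $R$ they are Legendrian moves. Each round lowers the size, so there are polynomially many rounds, each of polynomial length.

At the end, $tb_-(K_i)\ge-C$ for every $i$. If there are $k$ components, then
$$|R|=-\sum_i\bigl(tb_+(K_i)+tb_-(K_i)\bigr)\le kC-\tau(R). \qquad ∎$$

### 8.2. Split links

*Proof of Theorem 1.4 for split links.* We use induction on the number of components. By [14, Theorem 1.4] and Lemma 2.1, polynomially many exchange moves make a diagram of a split link disconnected. This means that the binding is divided into two intervals, each containing vertices, and no arc joins one interval to the other.

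After $O(n^2)$ further exchange moves, one part lies in a tiny square whose levels miss the other part. This square can be moved out of the way of any Legendrian move on the other part, at the cost of quadratically many exchange moves. So we may apply the inductive hypothesis to the two parts in turn. Each is one of finitely many sublinks of the given link, and size and $\tau$ are additive. ∎

### 8.3. Proofs of the main theorems

*Proof of Theorem 1.1.* Fix a link diagram $R_L$ whose front represents $L$. Let $F$ be any front of $L$, with complexity $c$. By Lemma 2.2(1), we may take $F$ to be the front of a diagram $R$ of size $O(c^2)$.

Theorem 1.4 converts $R$ into a diagram of size at most $C-\tau(R_L)$, by polynomially many Legendrian moves. Each move increases the size by at most one, so all the intermediate diagrams have polynomial size. By Lemma 2.2(2), the front changes by polynomially many Legendrian Reidemeister moves. The polynomial depends only on the smooth type.

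There are only finitely many combinatorial types of diagram with size at most $C-\tau(R_L)$. By Lemma 2.2(3), each one that represents $L$ is joined to $R_L$ by Legendrian moves. So a further number of moves, depending only on $L$, takes $F$ to the front of $R_L$. Two fronts of $L$ can now be joined through this fixed front. ∎

*Proof of Theorem 1.2.* Convert the given front to a link diagram by Lemma 2.2(1). A certificate is a sequence of Legendrian moves from this diagram to $R_L$. By the preceding proof, one of polynomial length exists when the front represents $L$. By Lemma 2.2(3), none exists otherwise. Each move can be checked in polynomial time. ∎
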